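\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{condition}{Condition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm{i}}

\title{Optimal prediction of gapped ground state properties\\ from polynomially many samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many samples are needed to predict ground state properties across an unknown family of gapped local Hamiltonians. The best guarantees known to us need $2^{\mathrm{polylog}(1/\eps)}$ samples for error $\eps$. We prove that polynomially many suffice, and we determine the exponent. If each interaction is a $\beta$-smooth function of at most $d^*$ parameters and the ground state is unique, then $n$ single-copy measurements give mean squared error $n^{-2\beta/(2\beta+d^*)+\tau}$ for any fixed $\tau>0$. This holds in every lattice dimension, for every distribution of the parameters, and uniformly in the system size. Up to $\tau$, the exponent is optimal already for one qubit. The running time is quasi-polynomial in $1/\eps$, as in earlier work. The difficulty is that a ground state does not inherit the low-dimensional structure of its Hamiltonian. We adapt a decomposition that Fan, Gu and Li introduced for diffusion models, and write the target as a sum of terms that are each either negligible or of low complexity. We also show that the local marginals of all unique gapped ground states are close to the members of a short, computable list. A convex variant of the method handles degenerate ground spaces and scalar labels, again with the optimal exponent.
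\end{abstract}

\section{Introduction}

Computing ground states is a basic task in condensed matter physics and chemistry, and it is intractable in the worst case even when there is a spectral gap. \citet{huang2022} showed that data change the picture. A classical learner that has seen measurements of some ground states in a gapped phase can predict local properties of the others. Their theorem is one of the main rigorous arguments for using machine learning in many-body physics, and a series of papers has since reduced the amount of data it requires \citep{lewis2024,rouze2024,wanner2024}.

These papers removed the dependence of the sample size on the number of qubits. The dependence on the precision remained superpolynomial. Every sample calls for the preparation of a many-body ground state, so it matters whether this cost belongs to the problem or to the methods. We show that it belongs to the methods. In terms of samples, a gapped phase is essentially no harder to learn than one of its interaction terms.

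\subsection{Ground state prediction and the problem under study}

Place a qubit at each site of a finite set $\Lambda\subset\mathbb Z^D$, and consider a family of Hamiltonians
\begin{equation}\label{eq:intro}
H(x)=\sum_a h_a(x_{J_a}),\qquad x\in[0,1]^d,\qquad |J_a|\le d^*.
\end{equation}
Each term acts on a few neighboring qubits and is an unknown $\beta$-smooth function of a few nearby parameters. The total number $d$ of parameters may be proportional to $|\Lambda|$. We assume that the spectral gap is bounded below on the whole cube, and write $\rho(x)$ for the ground state. The learner receives independent points $X_1,\dots,X_n$ from an unknown distribution $\mu$, together with the outcome of a measurement on each $\rho(X_i)$. The task is to estimate
\[
f_O(x)=\tr\big(O\rho(x)\big)
\]
to error $\eps$ in $L_2(\mu)$, where $O$ is a normalized sum of local observables. The usual assumption of bounded first derivatives is the case $\beta=1$.

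The gap implies that a local expectation is determined, up to $\eps$, by the parameters within distance $O(\log(1/\eps))$. There are about $\log^D(1/\eps)$ of them, and a grid on these parameters has quasi-polynomially many cells. This is the origin of the existing bounds. Although $H(x)$ is a sum of $d^*$-variate functions, $f_O$ is not, and it can contain interactions of every order. The existing results therefore leave the following question open.
\begin{center}\it
Can the ground state properties of a gapped phase be learned from $\mathrm{poly}(1/\eps)$ samples,\\ and if so, what is the right exponent?
\end{center}

\subsection{Contributions}

We answer both parts. Below, $\tau>0$ is an arbitrarily small constant.
\begin{itemize}
\item Suppose that the ground state is unique and that one copy of each $\rho(X_i)$ is measured in random Pauli bases. Then $O(\eps^{-2-d^*/\beta-\tau})$ samples suffice, whatever the size of the system (Theorem~\ref{thm:main}). Every procedure needs $\Omega(\eps^{-2-d^*/\beta})$ copies, even with joint quantum measurements (Theorem~\ref{thm:lower}).
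\item Suppose that the ground space may be degenerate, that $O$ is unknown, and that each sample carries only a noisy value of $f_O(X_i)$. Then $O(\eps^{-2-\max\{2,d^*/\beta\}-\tau}\log(e|\Lambda|))$ samples suffice, and this exponent is also optimal up to $\tau$ (Theorems~\ref{thm:scalar} and~\ref{thm:scalarlower}).
\end{itemize}
The lattice dimension and the gap do not enter either exponent. Both estimators are classical. They run in time that is nearly linear in $|\Lambda|$ and quasi-polynomial in $1/\eps$, like the earlier ones. We do not obtain polynomial running time, and we do not claim that the estimators are practical.

The method comes from a different subject. \citet{fan2025} study diffusion models for densities that factor into $d^*$-variate functions, a structure that is lost once the density is diffused. They write each factor as an anchor value plus a residual, and multiply out. A term with many residuals is negligible. A term with few residuals is built from low-dimensional and super-smooth pieces. We apply this dichotomy with the map from a Hamiltonian to its ground state in place of the diffusion.

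Our anchor is a coarse copy of the family \eqref{eq:intro}, described by $\mathrm{polylog}(1/\eps)$ bits, so all anchors can be enumerated. Given the anchor, the terms that are not negligible span a space of dimension about $\eps^{-d^*/\beta}$. The unknown interactions can then be fitted by linear regression, whereas a direct search over them would take exponential time. One more unknown remains: the state near the observable is not determined by the nearby terms of the Hamiltonian. Theorem~\ref{thm:list} shows that, for a unique gapped ground state, $\mathrm{polylog}(1/\eps)$ further bits determine it.

\subsection{Related works and comparisons}

In our normalization of the error, \citet{huang2022} use $d^{O(1/\eps^2)}$ samples from the uniform distribution. \citet{lewis2024} use the geometry of the lattice to obtain $2^{\mathrm{polylog}(1/\eps)}\log|\Lambda|$ samples for arbitrary $\mu$. Their setting is the closest to ours, and like them we assume that the locations of the parameters are known. \citet{wanner2024} remove the factor $\log|\Lambda|$. \citet{rouze2024} prove quasi-polynomial bounds that also cover thermal phases, and \citet{smid2025} treat long-range interactions. We do not consider these two extensions. \citet{che2024} obtain polynomial bounds when the total number of parameters is fixed, with an exponent that grows with that number. To our knowledge, no polynomial bound was available uniformly over gapped families with extensively many parameters.

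Expansions related to that of \citet{fan2025} appear in approximation theory. \citet{cohen2016} use a dyadic decomposition to bound Kolmogorov widths under holomorphic maps, and \citet{li2026} obtain nearly optimal bounds by a block dyadic expansion. Those results are asymptotic statements about a fixed map on a fixed compact set. Here the number of relevant variables grows with $1/\eps$, and fitting a separate expansion on each cell of a grid would again need quasi-polynomially many coefficients. We avoid this by computing the super-smooth factors on all cells from one anchor.

The physical tools are standard. We use the Lieb--Robinson bound and quasi-adiabatic continuation \citep{hastingswen2005,osborne2007,bachmann2012}. That a time-averaged local observable has the gapped ground state as an approximate eigenvector goes back to \citet{hastings2006} and \citet{kitaev2006}; \citet{chen2025} use it to measure a ground state without disturbing it. Theorem~\ref{thm:list} combines this fact with a dimension count in the spirit of \citet{nayak1999}. The treatment of the unknown state in Section~\ref{sec:scalar} follows the observation of \citet{aaronson2007} that predicting expectations takes a number of samples logarithmic in the dimension.

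\subsection{Organization}

Section~\ref{sec:setup} describes the model and the estimator. Section~\ref{sec:main} states the approximation results and the convergence rate. Section~\ref{sec:proof} proves the decomposition. Section~\ref{sec:scalar} treats scalar labels and degenerate ground spaces. The remaining proofs are in the appendix.

\subsection{Notations}

We write $B(z,r)$ for the sites of $\Lambda$ within $\ell_\infty$-distance $r$ of $z$. For matrices, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_F$ are the operator, trace and Frobenius norms. A matrix on some of the qubits is extended by the identity on the others. The norm of $L_2(\mu)$ is $\|\cdot\|_\mu$, and $\clip_b$ is the projection of $\mathbb R$ onto $[-b,b]$. Throughout,
\[
p=d^*/\beta,\qquad L=\log(1/\eps),
\]
and $\tau\in(0,1)$ is fixed. Numbered constants $c_0,c_1,\dots$ keep their values, while $c$ and $C$ may change from line to line. Constants depend only on $\tau$ and the model parameters $(D,\kappa,d^*,\beta,c_1,\gamma)$ introduced below. Running time counts operations on real numbers, with the diagonalization of a matrix charged polynomially in its size.

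\section{Setup and methodology}\label{sec:setup}

\subsection{Local interaction model}

Fix an integer $\kappa\ge1$. Each of the $d$ parameters is located at a known site, and each site carries at most $\kappa$ parameters. A \emph{Pauli string} is a tensor product of the matrices $I,\mathsf X,\mathsf Y,\mathsf Z$. It is \emph{local} if it is supported in some ball $B(o,\kappa)$, and we fix one such site $o$ as its center. Let $\mathcal T$ be the set of triples $a=(z,P_a,J_a)$ such that $z\in\Lambda$, $P_a\ne I$ is a Pauli string supported in $B(z,\kappa)$, and $J_a$ is a set of at most $d^*$ parameters located in $B(z,\kappa)$. The number of triples with a given $z$ is bounded by a constant.

Write $\beta=q+s$ with $q\in\{0,1,\dots\}$ and $0<s\le1$, and let $c_1\ge1$. A function on a cube is \emph{$(\beta,c_1)$-smooth} if its partial derivatives of orders $0,\dots,q$ are bounded by $c_1$, and those of order $q$ are $s$-H\"older with constant $c_1$.

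\begin{definition}[Local interaction model]
The class $\mathcal H$ consists of the families
\[
H(x)=\sum_{a\in\mathcal T}\theta_a(x_{J_a})P_a,\qquad x\in[0,1]^d,
\]
in which every $\theta_a$ is real and $(\beta,c_1)$-smooth.
\end{definition}

Expanding the terms of \eqref{eq:intro} in Pauli strings gives this form, up to a multiple of the identity. Since any $\theta_a$ may vanish, the learner need not know which interactions are present or which nearby parameters enter them.

Let $E_1(H)\le E_2(H)\le\cdots$ be the eigenvalues of $H$, and fix an integer $1\le g<2^{|\Lambda|}$. If $E_{g+1}(H)>E_g(H)$, let $\rho_H$ be $1/g$ times the spectral projection onto the $g$ lowest eigenvalues. We put $\rho(x)=\rho_{H(x)}$. The case $g=1$ is that of a unique ground state. The observables are
\begin{equation}\label{eq:obs}
O=\sum_{P\text{ local}}\alpha_PP,\qquad \alpha_P\in\mathbb R,\qquad\sum_P|\alpha_P|\le1.
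\end{equation}
By the Pauli $1$-norm bound of \citet{lewis2024}, a sum of geometrically local observables with $\|O\|\le1$ has this form after division by a constant.

\subsection{The proposed estimator}

\noindent\textbf{Measurements.} Each qubit of one copy of $\rho(X_i)$ is measured in an independent, uniformly random Pauli basis \citep{huang2020}. Let $P$ be a local string acting on $k$ qubits. If the bases agree with $P$ on these qubits, let $Y_{i,P}$ be $3^k$ times the product of their outcomes. Otherwise let $Y_{i,P}=0$. Then
\[
\E[Y_{i,P}\mid X_i]=f_P(X_i),\qquad |Y_{i,P}|\le c_Y:=3^{(2\kappa+1)^D}.
\]

\noindent\textbf{Least squares over a list of linear spaces.} The estimator uses two lists, neither of which depends on $H$ or on the data. The list $\mathcal L_P(\eps)$ of Theorem~\ref{thm:approx} consists of \emph{dictionaries}, that is, tuples $(\Phi_1,\dots,\Phi_m)$ of functions of $x$ whose values are Hermitian matrices on a ball $B(o,R)$. The list $\mathcal M(o,R,\delta)$ of Theorem~\ref{thm:list} consists of candidates for the marginal of $\rho(0)$ on that ball.

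\begin{algorithm}[ht]
\caption{Ground state prediction from single-copy measurements}\label{alg:main}
\begin{algorithmic}[1]
\State Choose $\eps$ and $\delta$ as in Condition~\ref{cond:par}.
\For{each local Pauli string $P$, with center $o$}
\State Minimize $\sum_{i=1}^n(Y_{i,P}-h(X_i))^2$ over the functions
\[
h(x)=\sum_{j=1}^m b_j\tr\big(\hat\rho\,\Phi_j(x)\big),\qquad (\Phi_j)\in\mathcal L_P(\eps),\quad \hat\rho\in\mathcal M(o,R,\delta),\quad b\in\mathbb R^m.
\]
\State Set $\hat f_P=\clip_{c_Y}\circ\,\hat h$, where $\hat h$ is a minimizer.
\EndFor
\State For any $O$ as in \eqref{eq:obs}, return $\hat f_O=\sum_P\alpha_P\hat f_P$.
\end{algorithmic}
\end{algorithm}

\section{Main result}\label{sec:main}

As in the earlier work, the family must stay gapped on the whole parameter cube.

\begin{condition}[Spectral gap]\label{cond:gap}
The family $H$ belongs to $\mathcal H$, and $E_{g+1}(H(x))-E_g(H(x))\ge\gamma$ for all $x\in[0,1]^d$, where $\gamma\in(0,1]$ is a known constant.
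\end{condition}

\subsection{Approximation error}

\begin{theorem}[Approximation error]\label{thm:approx}
There are constants $c_2,c_3$ with the following property. Let $\eps\le1/c_2$, and let $P$ be a local Pauli string with center $o$. One can construct a radius $R\le c_2L$ and a list $\mathcal L_P(\eps)$ of at most $\exp(L^{c_3})$ dictionaries on $B(o,R)$, each with
\[
m\le\eps^{-p-\tau},\qquad\sup_x\sum_{j=1}^m\|\Phi_j(x)\|^2\le1.
\]
The whole list can be evaluated at a point in time $\exp(L^{c_3})$. For every family satisfying Condition~\ref{cond:gap}, some dictionary in the list and some $b\in\mathbb R^m$ satisfy
\begin{equation}\label{eq:approx}
\sup_x\Big|f_P(x)-\sum_{j=1}^mb_j\tr\big(\rho(0)\Phi_j(x)\big)\Big|\le c_2\eps,\qquad \|b\|_2^2\le\eps^{-(p-2)_+-\tau}.
\end{equation}
\end{theorem}

Up to $\tau$, the size $m$ is what is needed to approximate one $\beta$-smooth function of $d^*$ variables. A quasi-polynomial quantity is still present, but it is now the length of a list, and only its logarithm enters the sample size. The next theorem does the same for the unknown state $\rho(0)$.

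\begin{theorem}[A short list of marginals]\label{thm:list}
Let $o\in\Lambda$, $r\ge1$ and $\delta\in(0,1)$. In time $\exp\{c_4(r^D+\log(1/\delta))^{D+1}\}$ one can write down a list $\mathcal M(o,r,\delta)$ of Hermitian matrices on $B(o,r)$ with the following property. For every family satisfying Condition~\ref{cond:gap} with $g=1$, the marginal of $\rho(0)$ on $B(o,r)$ is within $\delta$ of a member of the list in trace norm.
\end{theorem}

For comparison, a net of all states on $r^D$ qubits has size doubly exponential in $r^D$. The theorem does not say which member of the list is the right one. That depends on the whole system, and it is decided by the data.

\subsection{Convergence rate in mean squared error}

\begin{condition}[Choice of parameters]\label{cond:par}
Take $\eps=n^{-1/(2+p)}$ and $\delta=1/n$.
\end{condition}

\begin{theorem}[Error bound]\label{thm:main}
Assume Condition~\ref{cond:gap} with $g=1$, and Condition~\ref{cond:par}. There is a constant $c_5$ such that, for every $\Lambda$, every $\mu$, every $O$ as in \eqref{eq:obs} and all $n\ge c_5$,
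\[
\E\|\hat f_O-f_O\|_\mu^2\le c_5\,n^{-\frac{2\beta}{2\beta+d^*}+\tau}.
\]
Algorithm~\ref{alg:main} runs in time $|\Lambda|\exp\{(\log n)^{c_5}\}$.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
Let $\mu$ be uniform, let some ball $B(o,\kappa)$ carry at least $d^*$ parameters, and let $O=\mathsf X_o$. Let $\hat f$ be computed from $X_1,\dots,X_n$ and the outcome of any measurement on $\rho(X_1)\otimes\cdots\otimes\rho(X_n)$, which may depend on the $X_i$. Then some family satisfying Condition~\ref{cond:gap} with $g=1$ has
\[
\E\|\hat f-f_O\|_\mu^2\ge c\,n^{-\frac{2\beta}{2\beta+d^*}}.
\]
\end{theorem}

\begin{remark}
If the parameters enter $H(x)$ linearly, as coupling constants usually do, then $\beta$ can be taken arbitrarily large. In this case $O(\eps^{-2-\tau})$ samples suffice for any fixed $\tau>0$. This is almost the cost of estimating one expectation in one state.
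\end{remark}

\section{Proof of the approximation result}\label{sec:proof}

We first express $f_P$ through a holomorphic function of the coefficients near $P$. We then expand this function in residuals and sort the terms by size.

\subsection{Local simulation}

Call $H=\sum_a\theta_aP_a$, with real numbers $\theta_a$, \emph{admissible} if $\max_a|\theta_a|\le c_1+1$ and $E_{g+1}(H)-E_g(H)\ge\gamma/2$. By Weyl's inequality, $H$ is admissible whenever its coefficient vector is within $\ell_1$-distance $\gamma/4$ of that of some $H(x)$.

Fix a site, and write $B_r$ for the ball of radius $r$ around it. Let $H_R$ be the sum of the terms of $H$ supported in $B_R$. An \emph{$R$-copy} of $H$ is a Hermitian matrix $G$ on $B_R$ with $\|G-H_R\|\le e^{-R}$. There are at most $CR^D$ terms in $B_R$. Rounding their coefficients therefore gives an explicit set $\mathcal G_R$, of size at most $\exp(CR^{D+1})$, that contains an $R$-copy of every admissible $H$.

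Let $T\sim N(0,c_0R)$, and define
\[
\mathcal D(G,V)=\E\int_0^Te^{\ii tG}Ve^{-\ii tG}\,dt,\qquad \mathcal F(G,V)=\E\big[e^{\ii TG}Ve^{-\ii TG}\big].
\]
Let $U(G,V)$ be the value at $s=1$ of the solution of
\begin{equation}\label{eq:ode}
U'(s)=\ii\,\mathcal D(G+sV,V)\,U(s),\qquad U(0)=I.
\end{equation}
If $G$ and $V$ are Hermitian matrices on $B_R$, then $U(G,V)$ is a unitary on $B_R$. The following lemma collects the facts about gapped systems that we need. Versions of it are well known, and Appendix~\ref{app:filter} gives a proof.

\begin{lemma}\label{lem:filter}
The following holds for a sufficiently small constant $c_0\in(0,1)$. Let $R\ge2r\ge2$, let $H$ be admissible, and let $G$ be an $R$-copy of $H$.
\begin{enumerate}
\item[(a)] Let $V$ be a real combination of terms $P_a$ supported in $B_r$, and suppose that $H+sV$ is admissible for all $s\in[0,1]$. Then $U=U(G,V)$ satisfies
\[
\|\rho_{H+V}-U\rho_HU^\dagger\|_1\le C\|V\|e^{-cR}.
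\]
\item[(b)] Let $g=1$, let $\psi$ be the unit ground state vector of $H$, and let $Q$ be a Pauli string on $B_r$. Then
\[
\|\mathcal F(G,Q)\psi-\langle\psi,Q\psi\rangle\psi\|\le Ce^{-cR}.
\]
\end{enumerate}
\end{lemma}

In (a), the matrix $G+V$ is an $R$-copy of $H+V$. So (a) can be applied to the successive segments of a polygonal path of admissible Hamiltonians, and the errors add.

\subsection{Reduction to a super-smooth function}

Fix $P$ with center $o$, and let $\nu\ge2D+4$ be a constant to be chosen at the end. We take $c_2$ large, so that $L$ exceeds any constant that arises.

\medskip\noindent\textbf{Distant parameters.} Consider a parameter located at a site $z$ whose distance from $o$ is $k>5\kappa$. It affects a bounded number of terms, all supported in $B(z,2\kappa)$. By H\"older continuity, it can be moved to zero in a bounded number of steps, each changing the coefficient vector by at most $\gamma/4$ in $\ell_1$. Apply Lemma~\ref{lem:filter}(a) around $z$, with radius $k-\kappa-1$, to the resulting segments. The unitaries commute with $P$, so $f_P$ changes by at most $Ce^{-ck}$. There are at most $Ck^{D-1}$ parameters at distance $k$.

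Let $\mathcal I$ be the set of parameters in $B(o,r)$, and let $x^{\mathcal I}$ be $x$ with all other coordinates set to zero. Removing the distant parameters one at a time gives, for $r=\lceil CL\rceil$,
\begin{equation}\label{eq:local}
|f_P(x)-f_P(x^{\mathcal I})|\le\eps.
\end{equation}
Let $\mathcal S=\{a:J_a\cap\mathcal I\ne\emptyset\}$, so that $|\mathcal S|\le CL^D$. For $u\in\mathbb C^{\mathcal S}$ put $V[u]=\sum_{a\in\mathcal S}u_aP_a$. This matrix is supported in $B(o,r+2\kappa)$ and has norm at most $\|u\|_1$. We have
\[
H(x^{\mathcal I})=H(0)+V[v(x)],\qquad v_a(x)=\theta_a\big((x^{\mathcal I})_{J_a}\big)-\theta_a(0).
\]

\medskip\noindent\textbf{The anchor.} Put $\sigma_l=2^{-\beta l}$. For $a\in\mathcal S$, partition the cube of the variables $J_a\cap\mathcal I$ into dyadic cubes $Q$ of side $2^{-l}$, with centers $x_Q$. Let $\mathcal B_{a,l}$ consist of the functions $1_Q(x)\,(2^l(x-x_Q))^\alpha$ of these variables, with $|\alpha|\le q$. We use three properties of this basis.
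\begin{itemize}
\item It has at most $C2^{ld^*}=C\sigma_l^{-p}$ elements.
\item Its elements are bounded by one, and at most $C$ of them are nonzero at any point.
\item The coefficients of a function in its span are at most $C$ times the supremum norm of the function.
\end{itemize}
The piecewise Taylor polynomial $v_{a,l}$ of $v_a$ lies in this span, and $|v_a-v_{a,l}|\le C\sigma_l$.

Let $l_0$ be the first level with $\sigma_{l_0}\le L^{-\nu}$. Obtain $\bar v_a$ from $v_{a,l_0}$ by rounding its coefficients to multiples of $\sigma_{l_0}$. Then
\begin{equation}\label{eq:anchor}
\sup_x\|v(x)-\bar v(x)\|_1\le CL^{D-\nu}.
\end{equation}
The function $\bar v$ is described by at most $CL^{D+\nu p}$ coefficients, each taking one of $CL^\nu$ values. Let $R=\lceil C'L\rceil\ge2(r+2\kappa)$, with $C'$ a large constant, and let $G\in\mathcal G_R$ be an $R$-copy of $H(0)$ around $o$. We call $(G,\bar v)$ the \emph{true anchor}. It belongs to an explicit set of at most $\exp(L^C)$ candidate anchors. Each candidate will produce one dictionary.

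\medskip\noindent\textbf{Transport along the anchor.} Let $S=\lceil L^{(D+1)/\min(\beta,1)}\rceil$. Given a candidate $(G,\bar v)$ and a point $x$, put $y_0=0$ and $y_j=\bar v(jx/S)$ for $1\le j\le S$. Define
\[
W_x=U_S\cdots U_1,\qquad U_j=U\big(G+V[y_{j-1}],\,V[y_j-y_{j-1}]\big),\qquad Z_x(u)=U\big(G+V[y_S],\,V[u]\big),
\]
and
\[
A(x,u)=W_x^\dagger\,Z_x(u)^{-1}P\,Z_x(u)\,W_x.
\]
Consider the true anchor. Consecutive points $v((j-1)x/S)$ and $v(jx/S)$ differ by at most $CL^DS^{-\min(\beta,1)}\le C/L$ in $\ell_1$, and $v(0)=0$. By \eqref{eq:anchor}, the segment $[y_{j-1},y_j]$ stays within $\gamma/4$ of $v(jx/S)$, and the segment $[y_S,v(x)]$ stays within $\gamma/4$ of $v(x)$. So the whole path is admissible, and Lemma~\ref{lem:filter}(a) transports $\rho(0)$ to $\rho(x^{\mathcal I})$ with error at most $C(S+1)e^{-cR}\le\eps$. With \eqref{eq:local}, this gives
\begin{equation}\label{eq:rep}
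\big|f_P(x)-\tr\big(\rho(0)\,A(x,v(x)-\bar v(x))\big)\big|\le2\eps.
\end{equation}

For every candidate anchor, true or not, $A(x,u)$ is an entire function of $u$ and is Hermitian for real $u$. Let $u$ be complex with $\|u\|_1\le1/R$, and let $G'=G+V[y_S]+sV[u]$ with $s\in[0,1]$. This matrix is within $1/R$ of a Hermitian one, so $\|e^{\ii tG'}\|\le e^{|t|/R}$ and
\[
\|\mathcal D(G',V[u])\|\le R^{-1}\E\big[|T|e^{2|T|/R}\big]\le C.
\]
Gr\"onwall's inequality bounds $Z_x(u)$ and its inverse by a constant. Hence
\begin{equation}\label{eq:holo}
\|A(x,u)\|\le C\qquad\text{for all }u\in\mathbb C^{\mathcal S}\text{ with }\|u\|_1\le1/R.
\end{equation}

\subsection{Each term is negligible or of low complexity}

Let $l_*$ be the first level with $\sigma_{l_*}\le\eps^2$. Define the residuals
\[
\Delta_{a,l_0+1}=v_{a,l_0+1}-\bar v_a,\qquad \Delta_{a,l}=v_{a,l}-v_{a,l-1}\quad(l_0+1<l\le l_*).
\]
Then $\Delta_{a,l}$ lies in the span of $\mathcal B_{a,l}$, and $|\Delta_{a,l}|\le C\sigma_l$. Put $u^*_a=\sum_l\Delta_{a,l}$. Both $u^*$ and $v-\bar v$ have $\ell_1$-norm at most $CL^{D-\nu}\le L^{-\nu/2}/R$, and they differ by at most $CL^D\eps^2$. By \eqref{eq:holo} and Cauchy's estimate, replacing $v-\bar v$ by $u^*$ in \eqref{eq:rep} costs at most $CRL^D\eps^2\le\eps$. For the same reason, truncating the Taylor series of $A(x,\cdot)$ after degree
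\[
K=\Big\lceil\frac{2L}{\nu\log L}\Big\rceil
\]
costs at most $CL^{-\nu K/2}\le C\eps$.

A \emph{word} is a sequence $w=((a_1,l_1),\dots,(a_k,l_k))$ with $0\le k\le K$, $a_i\in\mathcal S$ and $l_0<l_i\le l_*$. Put
\[
A_w(x)=\frac1{k!}\,\partial_{u_{a_1}}\cdots\partial_{u_{a_k}}A(x,0),\qquad \Delta_w=\prod_{i=1}^k\Delta_{a_i,l_i},\qquad \sigma_w=\prod_{i=1}^k\sigma_{l_i}.
\]
Multiplying out the Taylor polynomial gives the decomposition
\begin{equation}\label{eq:decomp}
\sup_x\Big|f_P(x)-\sum_w\tr\big(\rho(0)A_w(x)\big)\,\Delta_w(x)\Big|\le C\eps.
\end{equation}
The factor $A_w$ is determined by the anchor, and $\Delta_w$ is a product of low-dimensional residuals.

All combinatorial factors are controlled by
\[
\Gamma=L^{(D+2)K}\le\eps^{-3(D+2)/\nu}.
\]
Indeed, $C^K\le\Gamma$ for each of the constants above, and the number of words is at most $(CL^{D+1})^K\le\Gamma$. For $k\ge1$, Cauchy's estimate for $\zeta\mapsto A(x,\sum_i\zeta_ie_{a_i})$ on the polydisc of radius $1/(kR)$ gives $\|A_w(x)\|\le C(kR)^k/k!$. Thus $\|A_w(x)\|\le C(eR)^K\le\Gamma/2$ for every word. We now separate two cases.

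\medskip\noindent\textbf{Negligible words: $\sigma_w<\eps\Gamma^{-3}$.} Since $|\Delta_w|\le\Gamma\sigma_w$, these words contribute at most $\eps$ to \eqref{eq:decomp} in total. We discard them.

\medskip\noindent\textbf{Words of low complexity: $\sigma_w\ge\eps\Gamma^{-3}$.} Let $\mathcal B_w$ be the indexed family of products $\phi_1\cdots\phi_k$ with $\phi_i\in\mathcal B_{a_i,l_i}$. Its cardinality is multiplicative, just as the size of the residuals is, and so
\[
|\mathcal B_w|\le\Gamma\sigma_w^{-p}\le\Gamma(\Gamma^3/\eps)^p.
\]
At most $\Gamma$ of these products are nonzero at any point, and $\Delta_w=\sum_{\phi\in\mathcal B_w}b'_{w,\phi}\,\phi$ with $|b'_{w,\phi}|\le\Gamma\sigma_w$.

\medskip
The dictionary of an anchor consists of the functions $\Phi_{w,\phi}=\Gamma^{-2}\phi A_w$, where $w$ has low complexity and $\phi\in\mathcal B_w$. It satisfies
\[
m\le\Gamma^{2+3p}\eps^{-p},\qquad \sum_{w,\phi}\|\Phi_{w,\phi}(x)\|^2\le\Gamma\cdot\Gamma\cdot\Gamma^{-4}\cdot\Gamma^2=1.
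\]
For the true anchor, the coefficients $b_{w,\phi}=\Gamma^2b'_{w,\phi}$ give error at most $C\eps$. They satisfy
\[
\|b\|_2^2\le\Gamma^7\sum_{w:\,\sigma_w\ge\eps\Gamma^{-3}}\sigma_w^{2-p}\le\Gamma^{8+3p}\eps^{-(p-2)_+}.
\]
Taking $\nu=3(D+2)(8+3p)/\tau$ makes $\Gamma^{8+3p}\le\eps^{-\tau}$. This proves \eqref{eq:approx} and the bound on $m$.

\medskip\noindent\textbf{Evaluation.} It is enough to compute a Hermitian approximation of $A_w(x)$ to accuracy $\eps\Gamma^{-2}$. Using it in the dictionary keeps $\|A_w\|\le\Gamma$ and adds at most $\eps$ to the error.

All matrices have size at most $\exp(CL^D)$. For Hermitian arguments, $\mathcal D(G,V)$ is explicit in an eigenbasis of $G$; see \eqref{eq:entries}. On each segment, the generator in \eqref{eq:ode} is Hermitian and $L^C$-Lipschitz in $s$. Freezing it on $N$ equal subintervals therefore evaluates $A(x,u)$, for real $u$ with $\|u\|_1\le1$, with error at most $L^C/N$. By \eqref{eq:holo} and $K\log K\le CL$, a $k$-th order difference quotient with a small step $\xi$ approximates $k!A_w(x)$ within $\xi e^{CL}$. It amplifies evaluation errors by at most $(2/\xi)^K$. So $\xi=e^{-C''L}$, with $C''$ large, and $N=\lceil e^{L^2}\rceil$ suffice. This completes the proof of Theorem~\ref{thm:approx}.\qed

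\section{Convergence rates for scalar labels and degenerate ground spaces}\label{sec:scalar}

We now allow any $g$ and an unknown observable $O$ of the form \eqref{eq:obs}. The data are i.i.d.\ pairs $(X_i,Y_i)$ with
\begin{equation}\label{eq:labels}
|Y_i|\le2,\qquad\big|\E[Y_i\mid X_i]-f_O(X_i)\big|\le\eps.
\end{equation}
This covers single measurement outcomes as well as labels that are accurate to within $\eps$. Theorem~\ref{thm:list} is no longer available, and the strings $P$ can no longer be fitted separately. We deal with both problems by fitting the state and the coefficients together.

\medskip\noindent\textbf{Trace norm estimator.} For each local $P$ and each dictionary in $\mathcal L_P(\eps)$, stack $\Phi_1(x),\dots,\Phi_m(x)$ vertically. Let $\Psi(x)$ be the direct sum of all these rectangular matrices. Theorem~\ref{thm:approx} gives $\|\Psi(x)\|\le1$. For a matrix $\Theta$ with the same block structure, put $h_\Theta(x)=\operatorname{Re}\tr(\Theta^\dagger\Psi(x))$. Let $\varphi(u)=\int_0^u\clip_2(s)\,ds$.

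\begin{algorithm}[ht]
\caption{Ground state prediction from scalar labels}\label{alg:scalar}
\begin{algorithmic}[1]
\State Set $\lambda=\eps^{-((p-2)_++\tau)/2}$.
\State Find $\hat\Theta$ that minimizes, to within $\eps^2$ and subject to $\|\Theta\|_1\le\lambda$, the convex function
\[
\widehat{\mathsf L}_n(\Theta)=\frac1n\sum_{i=1}^n\big\{\varphi(h_\Theta(X_i))-Y_i\,h_\Theta(X_i)\big\}.
\]
\State Return $\hat f=\clip_2\circ\,h_{\hat\Theta}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Error bound for scalar labels]\label{thm:scalar}
Assume Condition~\ref{cond:gap} and \eqref{eq:labels}, and let $\eps\le1/c_2$. There is a constant $c_6$ such that, for every $\mu$ and every
\[
n\ge\eps^{-2-\max\{2,\,d^*/\beta\}-2\tau}\log(e|\Lambda|),
\]
Algorithm~\ref{alg:scalar} satisfies $\E\|\hat f-f_O\|_\mu^2\le c_6\eps^2$. It runs in time $n|\Lambda|\exp(L^{c_6})$.
\end{theorem}

\begin{theorem}[Lower bound for scalar labels]\label{thm:scalarlower}
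Let $\mu$ be uniform. Suppose that some ball $B(o,\kappa)$ carries at least $d^*$ parameters, and that at least $\sqrt n$ sites carry a parameter. Let the labels take values in $\{-1,1\}$ with conditional mean $f_O(X_i)$. Then there is an observable of the form \eqref{eq:obs} such that, for every estimator $\hat f$, some family satisfying Condition~\ref{cond:gap} with $g=1$ has
\[
\E\|\hat f-f_O\|_\mu^2\ge c\,n^{-2/(2+\max\{2,\,d^*/\beta\})}.
\]
\end{theorem}

\begin{remark}
Our lower bounds use measurement noise, so they do not determine the best exponent for exact labels. We also do not know whether Theorem~\ref{thm:main} extends to $g>1$ when $d^*<2\beta$. The main remaining question is whether the running time can be made polynomial in $1/\eps$.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem:filter}}\label{app:filter}

We use the Lieb--Robinson bound \citep{lieb1972,hastingskoma2006} in the following form. For a Hamiltonian on a subset of $\mathbb Z^D$ with bounded range and bounded interaction strength per site, and for matrices $V,V'$ supported on nonempty sets $\Lambda_1,\Lambda_2$,
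\[
\big\|[e^{\ii tH}Ve^{-\ii tH},V']\big\|\le C\|V\|\,\|V'\|\,|\Lambda_2|\,e^{C|t|-\operatorname{dist}(\Lambda_1,\Lambda_2)}.
\]
Here $C$ depends only on $D$, the range and the strength.

Let $V$ be supported in $B_r$. By Duhamel's formula, its evolutions under $H$ and under $H_R$ differ by at most
\[
|t|\sup_{|s|\le|t|}\big\|[H-H_R,\,e^{\ii sH_R}Ve^{-\ii sH_R}]\big\|.
\]
Only the terms that meet both $B_R$ and its complement contribute. There are at most $CR^D$ of them, and they are at distance at least $R/2-2\kappa$ from $B_r$. Replacing $H_R$ by $G$ costs at most $2|t|e^{-R}\|V\|$. Hence
\[
\|e^{\ii tH}Ve^{-\ii tH}-e^{\ii tG}Ve^{-\ii tG}\|\le C\|V\|e^{C|t|-R/4}.
\]
Since $\E e^{C|T|}\le2e^{C^2c_0R/2}$, a small enough $c_0$ gives
\begin{equation}\label{eq:replace}
\|\mathcal D(H,V)-\mathcal D(G,V)\|+\|\mathcal F(H,V)-\mathcal F(G,V)\|\le C\|V\|e^{-R/8}.
\end{equation}

For (b), note that
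\[
\mathcal F(H,Q)\psi=\exp\{-c_0R(H-E_1)^2/2\}\,Q\psi.
\]
By the gap, this vector is within $e^{-c_0R\gamma^2/8}$ of $\langle\psi,Q\psi\rangle\psi$. Now apply \eqref{eq:replace}.

For (a), let $\Pi(s)=g\rho_{H+sV}$. Work in an eigenbasis of $H+sV$, and put $\omega=E_j-E_k$. Then
\begin{equation}\label{eq:entries}
\mathcal D(H+sV,V)_{jk}=V_{jk}\,\frac{e^{-c_0R\omega^2/2}-1}{\ii\omega},
\end{equation}
where the entry is zero if $\omega=0$. Both $\Pi'$ and $\ii[\mathcal D,\Pi]$ are Hermitian, and their diagonal blocks with respect to $\Pi$ vanish. For $k\le g<j$, differentiating $[H+sV,\Pi]=0$ gives $\Pi'_{jk}=-V_{jk}/\omega$. Therefore
\[
\big(\ii[\mathcal D,\Pi]-\Pi'\big)_{jk}=V_{jk}\,e^{-c_0R\omega^2/2}/\omega,\qquad\omega\ge\gamma/2.
\]
This block has rank at most $g$. Its Frobenius norm is at most $Ce^{-cR}\|V\Pi\|_F\le Ce^{-cR}\sqrt g\,\|V\|$, so its trace norm is at most $Ce^{-cR}g\|V\|$. Divide by $g$, and apply \eqref{eq:replace} to $H+sV$ and its copy $G+sV$. For $\rho_s=\rho_{H+sV}$ we obtain
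\[
\big\|\rho_s'-\ii[\mathcal D(G+sV,V),\rho_s]\big\|_1\le C\|V\|e^{-cR}.
\]
The left side is the trace norm of the derivative of $U(s)^\dagger\rho_sU(s)$. Integrating over $[0,1]$ proves (a).\qed

\section{Proof of Theorem~\ref{thm:list}}

Let $Q_1,\dots,Q_M$ be the Pauli strings on $B_r=B(o,r)$, so that $M=4^{|B_r|}$. Put $\zeta=\delta/M$. Choose $R\ge2r$ with $R\le C(r^D+\log(1/\delta))$ such that the bound in Lemma~\ref{lem:filter}(b) is at most $\zeta/(8M^2)$.

\medskip\noindent\textbf{Construction.} Carry out the following for each $G\in\mathcal G_R$ and each shift $k\in\{0,\dots,2M-1\}$. Partition $\mathbb R$ into half-open intervals with endpoints in $\zeta(\mathbb Z+k/(2M))$. For such an interval $I$, let $\Pi_j(I)$ be the corresponding spectral projection of $\mathcal F(G,Q_j)$, viewed as a matrix on $B_R$. For each $j$, these projections are mutually orthogonal and sum to the identity. By induction on $j$,
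\begin{equation}\label{eq:count}
\sum_{I_1,\dots,I_j}\|\Pi_j(I_j)\cdots\Pi_1(I_1)\|_F^2=2^{|B_R|}.
\end{equation}
Grow the sequences $(I_1,\dots,I_j)$ one entry at a time, and delete a sequence as soon as the Frobenius norm of its product is less than $1/2$. By \eqref{eq:count}, at most $4\cdot2^{|B_R|}$ sequences survive at each length. Each has at most $2^{|B_R|}$ extensions with a nonzero product.

For every surviving sequence of length $M$, add the matrix $2^{-|B_r|}\sum_jy_jQ_j$ to the list, where $y_j$ is the midpoint of $I_j$. The matrices $\mathcal F(G,Q_j)$ are explicit in an eigenbasis of $G$, so the total time is at most $\exp(CR^{D+1})$.

\medskip\noindent\textbf{Correctness.} Let $\psi$ be the ground state of $H(0)$, let $y_j^*=\langle\psi,Q_j\psi\rangle$, and let $G\in\mathcal G_R$ be an $R$-copy of $H(0)$. Each $y_j^*$ is at distance less than $\zeta/(4M)$ from an endpoint for at most one shift. There are $2M$ shifts, so for some shift this happens for no $j$. For that shift, let $I_j$ be the interval containing $y_j^*$. By Lemma~\ref{lem:filter}(b),
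\[
\|\psi-\Pi_j(I_j)\psi\|\le\frac{4M}{\zeta}\,\big\|(\mathcal F(G,Q_j)-y_j^*)\psi\big\|\le\frac1{2M}.
\]
Telescoping gives $\|\psi-\Pi_j(I_j)\cdots\Pi_1(I_1)\psi\|\le1/2$ for all $j\le M$. Each of these products therefore has operator norm at least $1/2$. The operator norm is the same on $B_R$ as on $\Lambda$, so the Frobenius norm on $B_R$ is also at least $1/2$, and the sequence survives. The marginal of $\psi$ equals $2^{-|B_r|}\sum_jy_j^*Q_j$. Its distance in trace norm from the listed matrix is at most $\sum_j|y_j-y_j^*|\le M\zeta=\delta$.\qed

\section{Proofs of the statistical results}

\subsection{Proof of Theorem~\ref{thm:main}}

We use the following consequence of \citet[Theorems 9.4, 9.5 and 11.4]{gyorfi2002}. Let $|Y|\le c_Y$, let $f=\E[Y\mid X=\cdot\,]$, and let $\widehat{\mathsf R}$ be the empirical mean squared error. Let $\mathcal V$ be the set of functions $\clip_{c_Y}\circ\,h$, where $h$ ranges over a union of $N$ linear spaces of dimension at most $m$. Then, for $u\ge1/n$,
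\[
\mathbb P\Big\{\sup_{h\in\mathcal V}\Big(\|h-f\|_\mu^2-2\big(\widehat{\mathsf R}(h)-\widehat{\mathsf R}(f)\big)\Big)>u\Big\}\le CN(Cn)^{2m+2}e^{-cnu},
\]
with constants depending only on $c_Y$. Integrating in $u$ bounds the expectation of the supremum by $C(m\log n+\log N)/n$. Clipping does not increase $\widehat{\mathsf R}$. So for any fixed function $h^*$ in one of the linear spaces of Algorithm~\ref{alg:main},
\begin{equation}\label{eq:oracle}
\E\|\hat f_P-f_P\|_\mu^2\le2\|h^*-f_P\|_\mu^2+C\,\frac{m\log n+\log N}{n}.
\end{equation}

Take the dictionary and the vector $b$ from Theorem~\ref{thm:approx}, and the matrix $\hat\rho$ from Theorem~\ref{thm:list}. By the Cauchy--Schwarz inequality, $\|\sum_jb_j\Phi_j(x)\|\le\|b\|_2$. Since $\delta=\eps^{2+p}$, replacing $\rho(0)$ by $\hat\rho$ in \eqref{eq:approx} costs at most $\delta\|b\|_2\le\eps$. This gives a function $h^*$ with $\sup_x|h^*(x)-f_P(x)|\le C\eps$.

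The two theorems also give $m\le\eps^{-p-\tau}$ and $\log N\le(\log n)^C$. The right side of \eqref{eq:oracle} is therefore at most $Cn^{-2/(2+p)+\tau}$, and $2/(2+p)=2\beta/(2\beta+d^*)$. The bound for $\hat f_O$ follows from $\sum_P|\alpha_P|\le1$ and convexity. Finally, there are at most $C|\Lambda|$ local strings, and for each of them the algorithm builds the two lists and solves $N$ linear least squares problems.\qed

\subsection{Proof of Theorem~\ref{thm:scalar}}

For each $P$, take the dictionary and the vector $b$ from Theorem~\ref{thm:approx}, and let $\rho_P$ be the marginal of $\rho(0)$ on $B(o,R)$. Let $\Theta^*$ have the block $\alpha_P\,b\otimes\rho_P$ at that dictionary, and zero blocks elsewhere. This block has trace norm $|\alpha_P|\,\|b\|_2$. Hence $\|\Theta^*\|_1\le\lambda$ and $\sup_x|h_{\Theta^*}(x)-f_O(x)|\le c_2\eps$.

Let $f=\E[Y\mid X=\cdot\,]$, $\mathsf L=\E\widehat{\mathsf L}_n$ and $\mathsf L_0=\E[\varphi(f(X))-Yf(X)]$. For $|y|\le2$, the quantity $\varphi(u)-\varphi(y)-y(u-y)$ equals $\int_y^u(\clip_2(s)-y)\,ds$. It lies between $(\clip_2(u)-y)^2/2$ and $(u-y)^2/2$. Thus
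\begin{equation}\label{eq:calib}
\tfrac12\|\clip_2\circ\,h_\Theta-f\|_\mu^2\le\mathsf L(\Theta)-\mathsf L_0\le\tfrac12\|h_\Theta-f\|_\mu^2.
\end{equation}
The loss is $4$-Lipschitz in the value $h_\Theta(X_i)$. Let $\xi_i$ be independent random signs. Symmetrization, the contraction inequality, and the duality of the trace and operator norms give
\[
\E\,\mathsf L(\hat\Theta)-\mathsf L(\Theta^*)\le\eps^2+\frac{8\lambda}{n}\,\E\Big\|\sum_{i=1}^n\xi_i\Psi(X_i)\Big\|.
\]
For fixed $N_1\times N_2$ matrices of norm at most one, the last expectation is at most $\sqrt{2n\log(N_1+N_2)}$ \citep[Theorem 4.1.1]{tropp2015}. Here $\log(N_1+N_2)\le L^C\log(e|\Lambda|)$. By the assumption on $n$,
\[
\lambda^2\log(N_1+N_2)/n\le L^C\eps^{4+\tau}\le C\eps^4.
\]
Together with \eqref{eq:calib} and $\|f-f_O\|_\mu\le\eps$, this proves the error bound.

Since $\varphi'$ is $1$-Lipschitz and $|h_\Theta|\le\lambda$ on the feasible set, the Frank--Wolfe method reaches accuracy $\eps^2$ in $O(\lambda^2/\eps^2)$ iterations \citep[Theorem 1]{jaggi2013}. Each iteration forms the gradient and finds a leading singular pair among its blocks. This takes time $n|\Lambda|\exp(L^C)$.\qed

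\subsection{Proofs of Theorems~\ref{thm:lower} and~\ref{thm:scalarlower}}

We use Assouad's lemma \citep[Theorem 2.12]{tsybakov2009} in the following form. Let $f_\omega=\sum_{j=1}^N\omega_jf_j$ for $\omega\in\{-1,1\}^N$, where the $f_j$ are orthogonal and $\|f_j\|_\mu^2\ge v$. Suppose that changing one sign changes the law of the data by at most $1/2$ in total variation. Then every estimator has $\max_\omega\E\|\hat f-f_\omega\|_\mu^2\ge Nv/4$.

Consider the families
\[
H(x)=-\sum_{z\in\Lambda}\big(\mathsf Z_z+\vartheta_z(x)\mathsf X_z\big).
\]
The ground state is a unique product state, the gap is at least $2$, and the expectation of $\mathsf X_z$ is $\vartheta_z/\sqrt{1+\vartheta_z^2}$.

For Theorem~\ref{thm:lower}, let $\vartheta_z=0$ for $z\ne o$. Let $J$ be a set of $d^*$ parameters in $B(o,\kappa)$, and let $k=\lceil n^{1/(2\beta+d^*)}\rceil$. Fix a nonzero smooth function $\chi$ with compact support in $(0,1)^{d^*}$, and let $\vartheta_o$ be
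\[
\vartheta^\omega(x)=\eta\,k^{-\beta}\sum_{j\in\{0,\dots,k-1\}^{d^*}}\omega_j\,\chi(kx_J-j).
\]
For a small constant $\eta$, this function is $(\beta,c_1)$-smooth. The bumps have disjoint supports and $\vartheta\mapsto\vartheta/\sqrt{1+\vartheta^2}$ is odd. So $f_O$ has the required form, with $N=k^{d^*}$ and $v\ge c\eta^2k^{-2\beta-d^*}$.

The one-qubit ground states for two values $\vartheta,\vartheta'$ satisfy
\[
1-|\langle\psi_\vartheta,\psi_{\vartheta'}\rangle|^2=\sin^2\Big(\frac{\arctan\vartheta-\arctan\vartheta'}{2}\Big)\le\frac{(\vartheta-\vartheta')^2}{4}.
\]
For any measurement, the outcome laws in two pure states $\psi,\psi'$ are within $(1-|\langle\psi,\psi'\rangle|^2)^{1/2}$ in total variation. Apply this to the $n$ copies, conditionally on the $X_i$, and use $1-\prod_i(1-t_i)\le\sum_it_i$ for $t_i\in[0,1]$. By Jensen's inequality, the laws of the data under neighboring $\omega,\omega'$ are within $\frac12\sqrt n\,\|\vartheta^\omega-\vartheta^{\omega'}\|_\mu\le C\eta\le1/2$. Assouad's lemma gives a risk of at least $ck^{-2\beta}$, which proves Theorem~\ref{thm:lower}.

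If $p\ge2$, Theorem~\ref{thm:scalarlower} follows, because the label can be produced by measuring $\mathsf X_o$. If $p<2$, take $N=\lceil\sqrt n\rceil$ sites, each carrying a parameter $x_z$. Put $\vartheta_z=\omega_z\eta(x_z-1/2)$ at these sites and $\vartheta_z=0$ elsewhere. Let $O$ be the average of $\mathsf X_z$ over these sites. Then $f_O=\sum_z\omega_zf_z$, where the $f_z$ are centered and independent under $\mu$, and $\|f_z\|_\mu^2$ is of order $\eta^2/N^2$. Since $|f_O|\le1/2$, the Kullback--Leibler divergence between neighboring laws is at most $Cn\eta^2/N^2\le C\eta^2$. For small $\eta$, Pinsker's inequality and Assouad's lemma give a risk of at least $c/N$, which is of order $n^{-1/2}$.\qed

\end{document}
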